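\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\ep}{\epsilon_{p}}
\newcommand{\aut}{\operatorname{aut}_{1}}

\newcounter{bean}
\newenvironment{letterlist}{\begin{list}{\rm ({\alph{bean}})}
      {\usecounter{bean}\setlength{\rightmargin}{\leftmargin}}}
      {\end{list}}

\begin{document}
\title{Moore's conjecture up to a logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At every prime $p$, the orders of the $p$-torsion elements in the $n^{th}$ homotopy
group of a rationally elliptic finite complex are shown to be bounded by a polynomial
in $n$. Ellipticity is then characterized, at any single prime, by the growth of
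torsion in the relative homotopy groups of rational equivalences.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Moore's Conjecture proposes that the rational homotopy groups of a finite complex
decide how large the orders of its torsion homotopy classes can be. In this paper a
\emph{finite complex} is a simply-connected space with the homotopy type of a finite
$CW$-complex. It is \emph{elliptic} if $\pi_{\ast}(X)\otimes\Q$ is finite dimensional,
and \emph{hyperbolic} otherwise. For a finitely generated abelian group $A$, let
$\ep(A)$ be the least $r\geq 0$ such that $p^{r}$ annihilates the $p$-primary torsion of $A$.
\medskip

\noindent
\textbf{Moore's Conjecture}: For a finite complex $X$, these conditions are equivalent:
\begin{letterlist}
   \item $X$ is elliptic;
   \item the sequence $\ep(\pi_{n}(X))$ is bounded for every prime $p$;
   \item the sequence $\ep(\pi_{n}(X))$ is bounded for some prime $p$.
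\end{letterlist}
\medskip

Boundedness has been proved for spheres~\cite{J,To}, finite $H$-spaces~\cite{Lo} and
odd primary Moore spaces~\cite{N}. Results for hyperbolic spaces may be found
in~\cite{NS,Se,St,Hu}. Hao, Sun and Theriault~\cite{HST} verified the conjecture for
generalized moment-angle complexes, and Eldridge~\cite{E} has treated further polyhedral
products. Two older theorems are closest to what follows. McGibbon and
Wilkerson~\cite{MW} showed that~(a) implies boundedness at all but finitely many primes.
Barratt~\cite{Ba} showed that $\ep(\pi_{n}(X))=O(\log n)$ if $X$ is a suspension whose
identity map has finite order. For a general elliptic complex at one of the primes
excluded in~\cite{MW}, we know of no earlier sublinear bound.

We prove a logarithmic bound for every elliptic complex at every prime.

\begin{theorem}
   \label{main}
   Let $X$ be an elliptic finite complex. There are integers $e\geq 0$ and $M\geq 1$,
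   depending only on $X$, such that for every prime $p$ and every $n\geq 2$ the
   $p$-primary torsion of $\pi_{n}(X)$ is annihilated by
   \[p^{e}\,M^{\lceil\log_{2}n\rceil}.\]
   In particular, $\ep(\pi_{n}(X))=O(\log n)$.
\end{theorem}

Thus the orders of $p$-torsion elements grow at most polynomially in the dimension.
At the primes not dividing $M$ this recovers the exponents of McGibbon and Wilkerson.
Ellipticity is needed: Proposition~\ref{example} gives a finite complex in which the
orders grow exponentially. Theorem~\ref{main} falls short of the implication
(a)$\Rightarrow$(b) by the logarithm, and we make no claim that the logarithm can be removed.

If relative homotopy groups are used, and boundedness is replaced by slow growth,
then the full equivalence holds. For a map $X\to X'$, the groups $\pi_{n}(X',X)$
are those of the mapping cylinder relative to $X$.

\begin{theorem}
   \label{relative}
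   For a finite complex $X$, these conditions are equivalent:
   \begin{letterlist}
      \item $X$ is elliptic;
      \item for every prime $p$, every rational equivalence $X\to X'$ of finite complexes
            satisfies $\ep(\pi_{n}(X',X))=O(\log n)$;
      \item for some prime $p$, every rational equivalence $X\to X'$ of finite complexes
            satisfies $\ep(\pi_{n}(X',X))=o(n)$.
   \end{letterlist}
\end{theorem}

For example, Theorem~\ref{main} applies to each finite, simply-connected polyhedral
product that meets the ellipticity criterion of~\cite{HST}. It also applies to
$(\underline{CA},\underline{A})^{K}$ for an arbitrary simplicial complex $K$ without
ghost vertices, provided each $A_{i}$ is a connected finite $CW$-complex with trivial
rational homology, such as $\mathbb{R}P^{2}$. No decomposition of the loop space is
needed in either case.

The proof of Theorem~\ref{main} has two parts. If $T$ is a rationally trivial finite
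complex then $\Omega T$ has finite stable order, and each multiplication by that order
doubles the connectivity of a space through which the power map factors. This gives
the logarithm. A general elliptic complex is then linked, by finitely many fibrations
involving spheres, to a map that factors through such a $T$.

\section{Torsion ingredients}
\label{sec:torsion}

This section deals with \emph{torsion complexes}, meaning finite complexes with
trivial reduced rational homology. The result is Theorem~\ref{torsion}. All spaces are
pointed and have the homotopy type of $CW$-complexes. Say that a space $A$ has
\emph{stable order dividing $M$} if $M$ times the identity map of the spectrum
$\Sigma^{\infty}A$ is null homotopic.

\begin{lemma}
   \label{doubling}
   Let $A$ have stable order dividing $M$, and let $f\colon\Sigma A\to W$ be a map to a
   simply-connected space. For each $j\geq 0$, the element $M^{j}f$ of the group
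   $[\Sigma A,W]$ factors through a $2^{j}$-connected space.
\end{lemma}

\begin{proof}
The case $j=0$ holds by hypothesis. Suppose that $M^{j}f\simeq b\circ a$, where
$a\colon\Sigma A\to W_{j}$ and $W_{j}$ is $2^{j}$-connected. Let $W_{j+1}$ be the homotopy
fibre of the stabilization map $W_{j}\to\Omega^{\infty}\Sigma^{\infty}W_{j}$. By the
Freudenthal Suspension Theorem, this map is an isomorphism on $\pi_{i}$ for
$i\leq 2^{j+1}$ and an epimorphism for $i=2^{j+1}+1$. So $W_{j+1}$ is $2^{j+1}$-connected.
The map $Ma$ is stably null, so it lifts to $W_{j+1}$. Hence
$M^{j+1}f\simeq b\circ(Ma)$ factors through $W_{j+1}$.
\end{proof}

The next lemma is where finiteness is used. Exponents for the loop space homology of
certain rationally trivial spaces were obtained earlier by Levi~\cite{Le}.

\begin{lemma}
   \label{stableorder}
   Let $T$ be a torsion complex, let $e_{i}$ be the exponent of the finite group
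   $H_{i}(T;\Z)$ for $i\geq 2$, and let $M=\prod_{i\geq 2}e_{i}^{2}$. Then $\Omega T$ has
   stable order dividing $M$.
\end{lemma}

\begin{proof}
Take a homology decomposition $\ast=T_{1}\subseteq T_{2}\subseteq\cdots\subseteq T_{d}\simeq T$
as in \cite[Section 4.H]{Ha}. Thus $T_{i}=T_{i-1}\cup CA_{i}$, where $A_{i}$ is a finite wedge of
complexes $S^{i-1}\cup_{k}e^{i}$ with $k\mid e_{i}$. Let $F_{i}$ be the restriction of the
path fibration of $T$ to $T_{i}$. Then $F_{1}=\Omega T$ and $F_{d}$ is contractible, so
$F_{d}/F_{1}\simeq\Sigma\Omega T$. A fibration over a cone is fibre homotopically
trivial, so
\[F_{i}/F_{i-1}\simeq\Sigma A_{i}\wedge(\Omega T)_{+}.\]
On a mod-$k$ Moore spectrum, multiplication by $k$ factors through the pinch map to the
top cell, which has order $k$. Therefore $F_{i}/F_{i-1}$ has stable order dividing $e_{i}^{2}$.

If $A\to B\to C$ is a cofibration of spectra, and the identity maps of $A$ and $C$ are
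annihilated by $a$ and $c$, then $c\cdot 1_{B}$ lifts to $A$, so $ac\cdot 1_{B}=0$.
Apply this inductively to the cofibrations
$F_{i-1}/F_{1}\to F_{i}/F_{1}\to F_{i}/F_{i-1}$.
\end{proof}

\begin{theorem}
   \label{torsion}
   Let $T$ and $M$ be as in Lemma~\ref{stableorder}. Then
   $M^{\lceil\log_{2}n\rceil}\,\pi_{n}(T)=0$ for all $n\geq 2$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{doubling} to the evaluation map $ev\colon\Sigma\Omega T\to T$. It shows
that $M^{j}ev$ factors through a $2^{j}$-connected space $W_{j}$. The adjoint of $M^{j}ev$ is
the $M^{j}$-power map of $\Omega T$, which therefore factors through $\Omega W_{j}$.
This power map induces multiplication by $M^{j}$ on $\pi_{n-1}(\Omega T)\cong\pi_{n}(T)$,
and $\pi_{n-1}(\Omega W_{j})=0$ for $n\leq 2^{j}$.
\end{proof}

\section{Rational ingredients}
\label{sec:rational}

This section builds the fibrations that link an elliptic complex to a torsion complex.
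We use Sullivan and Quillen models as in~\cite{FHT}, and two standard facts about
rationalization from~\cite[Chapter II]{HMR}. Let $Y$ be a finite complex. First, the map
\[[Y,\Omega S^{2i+1}]\longrightarrow[Y,K(\Q,2i)]=H^{2i}(Y;\Q)\]
is a rationalization of nilpotent groups. Second, if $\aut Y$ is the component of the
identity in the space of self-maps of $Y$, then
$\pi_{k}(\aut Y)\otimes\Q\cong\pi_{k}(\aut Y_{\Q})$ for $k\geq 2$.

\begin{lemma}
   \label{approx}
   Let $K$ be a finite complex and let $W$ be a simply-connected space with
   $H_{\ast}(W;\Q)$ finite dimensional. Any map $K\to W$ extends to a rational
   equivalence $K'\to W$, where $K'$ is a finite complex containing $K$.
\end{lemma}

\begin{proof}
Regard the map as an inclusion. The graded vector space $H_{\ast}(W,K;\Q)$ is finite
dimensional. If it is nonzero, let $m\geq 2$ be its lowest nonzero degree. The relative
Hurewicz Theorem, applied after rationalization, gives
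$\pi_{m}(W,K)\otimes\Q\cong H_{m}(W,K;\Q)$. Attach an $m$-cell to $K$ along an element of
infinite order in $\pi_{m}(W,K)$, and extend the map over the cell using that element.
By the exact sequence of a triple, this lowers the total dimension of the relative rational
homology by one. The result follows by induction.
\end{proof}

Call a map $Y\to Z$ \emph{rationally null} if its composite with $Z\to Z_{\Q}$ is null homotopic.

\begin{corollary}
   \label{nullmap}
   A rationally null map from a finite complex $Y$ to a simply-connected space $Z$
   factors through a torsion complex.
\end{corollary}

\begin{proof}
The map lifts to the homotopy fibre of $Z\to Z_{\Q}$. Since $Y$ is simply-connected, it
lifts further to the universal cover $W$ of that fibre. The homotopy groups of $W$ are
torsion groups, so $\widetilde{H}_{\ast}(W;\Q)=0$. Now apply Lemma~\ref{approx} to $Y\to W$.
\end{proof}

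Next, even dimensional rational homotopy is removed. Killing even cohomology classes
with odd spheres is a familiar operation on Sullivan models. Here it has to be done
with finite complexes. The following realization lemma is known, see~\cite{BK}, and a short proof is included.

\begin{lemma}
   \label{bundle}
   Let $Y$ be a finite complex with $H^{2i}(Y;\Q)\neq 0$, where $i\geq 1$. There is a sphere
   bundle $S^{2i-1}\to Y'\to Y$ with nonzero rational Euler class such that $Y'$ is a finite complex.
\end{lemma}

\begin{proof}
If $i=1$, take the circle bundle of an indivisible class in the free abelian group
$H^{2}(Y;\Z)$. Its total space is simply-connected.

Let $i\geq 2$. Choose a map $Y\to\Omega S^{2i+1}$ that is nonzero on $H^{2i}(-;\Q)$. It factors
through a finite stage $J_{k}$ of the James construction on $S^{2i}$. So it suffices to
find a map $J_{k}\to BU(i)$ for which the Chern class $c_{i}$ is nonzero on $J_{1}=S^{2i}$.
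Such a map exists on $J_{1}$, by Bott's calculation of the Chern classes of bundles over spheres.
Given one on $J_{j}$, the obstruction to extending it over the next cell lies in the finite
group $\pi_{2i(j+1)-1}(BU(i))$. The self-map of the James construction induced by a map
of degree $d$ on $S^{2i}$ has degree $d^{j+1}$ on that cell. Precomposing with it, for
suitable $d\neq 0$, removes the obstruction and keeps $c_{i}$ nonzero.
\end{proof}

\begin{proposition}
   \label{odd}
   Let $X$ be an elliptic finite complex. There are elliptic finite complexes
   $X=X_{0},X_{1},\ldots,X_{s}$ and bundles $X_{j+1}\to X_{j}$, each with fibre an odd
   dimensional sphere, such that $\pi_{\ast}(X_{s})\otimes\Q$ is concentrated in odd degrees.
\end{proposition}

\begin{proof}
Choose $m$ so that $\pi_{2l}(X)\otimes\Q=0$ for $l>m$. Given $X_{j}$, let $i\geq 1$ be least with
$H^{2i}(X_{j};\Q)\neq 0$. Stop if there is no such $i\leq m$. Otherwise let $X_{j+1}\to X_{j}$
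be the bundle in Lemma~\ref{bundle}. As $H^{1}(X_{j};\Q)=0$, the Gysin sequence shows that
$H^{2l}(X_{j+1};\Q)=0$ for $0<l<i$, and that the dimension of $H^{2i}$ drops by one. So the
process stops at a space $X_{s}$ with $H^{2l}(X_{s};\Q)=0$ for $0<l\leq m$.

An odd sphere has no even dimensional rational homotopy. Hence
$\pi_{2l}(X_{s})\otimes\Q$ injects into $\pi_{2l}(X)\otimes\Q$, and so vanishes for $l>m$.
The minimal Quillen model of $X_{s}$ is a free Lie algebra on the desuspension of
$\widetilde{H}_{\ast}(X_{s};\Q)$. It has no generators of odd degree $\leq 2m-1$, so it is zero in those
degrees. Its homology in degree $2l-1$ is $\pi_{2l}(X_{s})\otimes\Q$, which therefore vanishes
for $l\leq m$ as well.
\end{proof}

The remaining generators are removed from the top, by making the space a fibre. This uses
Gottlieb's relation between evaluation subgroups and fibrations over spheres~\cite{G}.

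\begin{lemma}
   \label{square}
   Let $Y$ be a finite complex with minimal Sullivan model $(\Lambda V\otimes\Lambda y,d)$, where
   $y$ has degree $2k-1$, $dV\subseteq\Lambda V$ and $dy=c\in\Lambda V$. There is a homotopy fibration
   \[Y\longrightarrow Y'\longrightarrow S^{2k}\]
   in which $Y'$ is a finite complex with minimal model $(\Lambda V\otimes\Lambda y',d)$ and $dy'=c^{2}$.
   The map $Y\to Y'$ is represented by the morphism that fixes $V$ and sends $y'$ to $cy$.
\end{lemma}

\begin{proof}
Let $(\Lambda(u,v),D)$ be the minimal model of $S^{2k}$, with $Du=0$ and $Dv=u^{2}$. Extend $D$ to
\[\mathcal{E}=\Lambda(u,v)\otimes\Lambda V\otimes\Lambda y\]
by setting $D=d$ on $V$ and $Dy=c-u$. This relative Sullivan algebra defines a fibration over
$S^{2k}_{\Q}$ with fibre $Y_{\Q}$. The element $y'=v+(c+u)y$ satisfies $Dy'=c^{2}$, and
$\mathcal{E}$ is the tensor product of $\Lambda V\otimes\Lambda y'$ with the contractible algebra
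$\Lambda(y,Dy)$. Restriction to the fibre sets $u=v=0$, so it sends $y'$ to $cy$.

The fibration is classified by an element of $\pi_{2k-1}(\aut Y_{\Q})$. A nonzero multiple
of this element comes from $\pi_{2k-1}(\aut Y)$, and so defines a fibration
$Y\to Y'\to S^{2k}$. This maps to the rational fibration by rationalization on the fibre and
by a rational equivalence on the base. Hence $Y'$ and the map $Y\to Y'$ have the stated models.
Finally, $Y'\simeq Y\cup(D^{2k}\times Y)$ is a finite complex.
\end{proof}

\begin{proposition}
   \label{null}
   Let $Y$ be an elliptic finite complex whose rational homotopy is concentrated in odd
   degrees. There are finite complexes $Y=Y_{0},Y_{1},\ldots,Y_{t}$ and homotopy fibrations
   $Y_{j}\to Y_{j+1}\to S^{2k_{j}}$ such that the composite $Y\to Y_{t}$ is rationally null.
\end{proposition}

\begin{proof}
The minimal model of $Y$ is a finite dimensional exterior algebra $\Lambda(y_{1},\ldots,y_{r})$
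with $dy_{i}\in\Lambda(y_{1},\ldots,y_{i-1})$. Put $c=dy_{r}$. Apply Lemma~\ref{square} $q$ times, first to
$y_{r}$ and then to each successive replacement for it. This replaces $y_{r}$ by an odd
degree generator $z_{r}$ with $dz_{r}=c^{2^{q}}$. The composite morphism of models fixes the other
generators and sends $z_{r}$ to $c^{2^{q}-1}y_{r}$. Since $c$ is nilpotent, we may choose $q\geq 1$ so
that $z_{r}$ is a cocycle and is sent to zero.

Now $y_{r-1}$ occurs in the differential of no generator. So a second round of the same
construction replaces it by a cocycle $z_{r-1}$ that is sent to zero. After $r$ rounds we reach a
space $Y_{t}$ with model $\Lambda(z_{1},\ldots,z_{r})$. Each $z_{i}$ is fixed by the morphisms of the
rounds after its own, and is sent to zero by the morphism of its own round. Thus $Y\to Y_{t}$ is
represented by the trivial morphism.
\end{proof}

\section{Loop space ingredients}
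\label{sec:loops}

This section supplies two results needed for the hyperbolic case of Theorem~\ref{relative}.
The first gives a left inverse for the Hurewicz homomorphism $h$ of a loop space, up to a power
of $p$ that does not depend on the space. It combines Curtis's connectivity theorem with the
logarithm of a nilpotent group, as used by Quillen~\cite{Q}.

\begin{proposition}
   \label{hurewicz}
   Let $Z$ be simply-connected, let $p$ be a prime and let $m\geq 1$. There is a homomorphism
   $\rho\colon H_{m}(\Omega Z;\Z)\to\pi_{m}(\Omega Z)\otimes\Zp$ such that
   $\rho(h(\alpha))=p^{m+1}\alpha$ for all $\alpha\in\pi_{m}(\Omega Z)$.
\end{proposition}

\begin{proof}
Put $r=2^{m+1}$. We begin with a construction that is natural in a free group $\Phi$. Let
$\gamma_{k}\Phi$ be its lower central series, let $V$ be its abelianization, and let $I$ be the
augmentation ideal of the ring $A=\Z[\Phi]/\langle g-1\rangle^{r}$, where $\langle g-1\rangle$ is the
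augmentation ideal of $\Z[\Phi]$. By the theorems of Magnus and
Witt~\cite[Chapter 5]{MKS}, $A$ is torsion-free, $I^{k}/I^{k+1}\cong V^{\otimes k}$ for $k<r$, and
$g\mapsto g-1$ identifies $\gamma_{k}\Phi/\gamma_{k+1}\Phi$ with the Lie power $L_{k}(V)$, which is a
direct summand of the abelian group $V^{\otimes k}$.

Let $\mathfrak{n}\subseteq A\otimes\Q$ be the rational Lie algebra generated by the elements $\log g$
for $g\in\Phi$. By the Baker--Campbell--Hausdorff formula, $\exp(\mathfrak{n})$ is a group, and
$\mathfrak{n}$ is the free nilpotent Lie algebra on the logarithms of a basis of $\Phi$. Define
\[N(\Phi)=\exp(\mathfrak{n})\cap(A\otimes\Zp),\qquad N_{k}=N(\Phi)\cap(1+I^{k}\otimes\Q).\]
For $k<r$, taking leading terms embeds $N_{k}/N_{k+1}$ in
\[(L_{k}(V)\otimes\Q)\cap(V^{\otimes k}\otimes\Zp)=L_{k}(V)\otimes\Zp.\]
The embedding is onto, because $\exp(t\log g)=\sum_{j}\binom{t}{j}(g-1)^{j}$ lies in $N_{k}$ whenever
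$g\in\gamma_{k}\Phi$ and $t\in\Zp$. So the homomorphism $\Phi/\gamma_{r}\Phi\to N(\Phi)$ is
$p$-localization on each filtration quotient.

The series for $\log g$ involves only denominators $j<2^{m+1}$, so $p^{m}\log g\in I\otimes\Zp$.
Also $p^{j}/j!\in\Zp$ for every $j$. Hence there is a natural map of pointed sets
\[\kappa\colon\Z[\Phi]\longrightarrow N(\Phi),\qquad
   \kappa\Big(\sum n_{g}\,g\Big)=\exp\Big(p^{m+1}\sum n_{g}\log g\Big).\]

Apply this in each simplicial degree to the Kan loop group $G$ of a $1$-reduced simplicial model
of $Z$. This is a connected free simplicial group that models $\Omega Z$. Curtis~\cite{C} proved that
$\gamma_{r}G$ is $\lceil\log_{2}r\rceil$-connected. Therefore $\pi_{m}(G)\cong\pi_{m}(G/\gamma_{r}G)$,
and the five lemma, applied along the filtration, gives $\pi_{m}(N(G))\cong\pi_{m}(G)\otimes\Zp$.
Let $\rho$ be the map induced by $\kappa$ on $\pi_{m}(\Z[G])=H_{m}(G;\Z)$. The Hurewicz homomorphism is
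induced by $g\mapsto g-1$, and $\kappa(g-1)=g^{p^{m+1}}$. So $\rho\circ h$ is multiplication by $p^{m+1}$.
\end{proof}

\begin{proposition}
   \label{divisible}
   Let $X$ be a finite complex and let $p$ be a prime. There is a rational equivalence
   $f\colon X\to X'$ of finite complexes such that, for all $m\geq 1$,
   \[(\Omega f)_{\ast}\,H_{m}(\Omega X;\Z)\subseteq p^{4m}H_{m}(\Omega X';\Z).\]
\end{proposition}

\begin{proof}
We may assume that $X$ has trivial $1$-skeleton. Write $X_{\Q}$ as the union of finite
$CW$-complexes $X=K_{0}\subseteq K_{1}\subseteq\cdots$, also with trivial $1$-skeleta. Choose
Adams--Hilton models~\cite{AH} $A(K_{0})\subseteq A(K_{1})\subseteq\cdots$, each extending the previous
one, and let $B$ be their union. Thus $A(K_{j})$ is a differential tensor algebra over $\Z$, with
a generator of degree $i-1$ for each $i$-cell, $i\geq 2$, and its homology is $H_{\ast}(\Omega K_{j};\Z)$.
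Let $\iota\colon A(X)\to B$ be the inclusion and put $q=p^{4\dim X}$. The reduced homology of
$\Omega X_{\Q}$ is a rational vector space, so $B/qB$ has no homology in positive degrees.

We construct a morphism of differential algebras $\theta\colon A(X)\to B$ that sends every generator
into $qB$, together with a map $S$ of degree one satisfying
\[S(xy)=S(x)\theta(y)+(-1)^{|x|}\iota(x)S(y),\qquad\iota-\theta=dS+Sd.\]
Let $v$ be a generator, and suppose that $\theta$ and $S$ are defined on the subalgebra generated in
lower degrees. The element $c=\iota(v)-S(dv)$ satisfies $dc=\theta(dv)\in qB$. So $c$ is a cycle modulo $q$,
and there is a $b\in B$ with $c-db\in qB$. Set $S(v)=b$ and $\theta(v)=c-db$. Then $d\theta(v)=\theta(dv)$.
The identity $\iota-\theta=dS+Sd$ holds on $v$, and it passes to products by the formula for $S(xy)$.
This completes the induction.

As $A(X)$ has finitely many generators, $\theta$ and $S$ take values in some $A(K_{j})$, and $\theta$
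sends the generators into $qA(K_{j})$. A word of degree $m$ in $A(X)$ has length at least $m/\dim X$.
So for any cycle $z$ of degree $m$ we have $\theta(z)=p^{4m}z'$ with $z'\in A(K_{j})$. Here $z'$ is a cycle,
since $A(K_{j})$ is torsion-free. The maps $\iota$ and $\theta$ are chain homotopic, so the image of
$H_{m}(\Omega X;\Z)$ in $H_{m}(\Omega K_{j};\Z)$ is divisible by $p^{4m}$.

Finally, use Lemma~\ref{approx} to extend $K_{j}\to X_{\Q}$ to a rational equivalence $X'\to X_{\Q}$.
The composite $X\to K_{j}\to X'$ has the required properties.
\end{proof}

\section{Moore's conjecture}
\label{sec:moore}

The results of Section~\ref{sec:rational} combine to give Theorem~\ref{reduction}, from which
Theorem~\ref{main} follows. It also shows that any bound on torsion in the homotopy groups of
torsion complexes carries over to all elliptic complexes.

Two facts will be used. If $A\to B\to C$ is an exact sequence of finite abelian groups then
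\begin{equation}
   \label{exact}
   \ep(B)\leq\ep(A)+\ep(C).
\end{equation}
Also, for each sphere $S^{k}$ the numbers $\ep(\pi_{n}(S^{k}))$ are bounded independently of both $p$
and $n$. Indeed, James~\cite{J} for $p=2$ and Toda~\cite{To} for odd $p$ proved that
$\ep(\pi_{n}(S^{2i+1}))\leq 2i$. The even case follows from the homotopy fibration
$S^{2i-1}\to\Omega S^{2i}\to\Omega S^{4i-1}$.

\begin{theorem}
   \label{reduction}
   Let $X$ be an elliptic finite complex. There are a torsion complex $T$ and an integer $e\geq 0$
   such that, for every prime $p$ and every $n\geq 2$,
   \[\ep(\pi_{n}(X))\leq e+\ep(\pi_{n}(T)).\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{odd} to $X$, and then Proposition~\ref{null} to $Y=X_{s}$. This gives maps
\[X=X_{0}\longleftarrow\cdots\longleftarrow X_{s}=Y=Y_{0}\longrightarrow\cdots\longrightarrow Y_{t}.\]
By Corollary~\ref{nullmap}, the composite $Y\to Y_{t}$ factors through a torsion complex $T$.
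All these spaces are elliptic. Choose $n_{0}$ so that they, and the $s+t$ spheres that occur, have
finite homotopy groups in all dimensions $\geq n_{0}-1$. Let $e_{0}$ bound $\ep$ on the homotopy groups
of those spheres, for all $p$.

Let $n\geq n_{0}$. The image of $\pi_{n}(Y)$ in $\pi_{n}(Y_{t})$ is a subquotient of $\pi_{n}(T)$. The kernel
of $\pi_{n}(Y_{j})\to\pi_{n}(Y_{j+1})$ is a quotient of $\pi_{n+1}(S^{2k_{j}})$. So repeated use of~(\ref{exact}) gives
\[\ep(\pi_{n}(Y))\leq te_{0}+\ep(\pi_{n}(T)).\]
The cokernel of $\pi_{n}(X_{j+1})\to\pi_{n}(X_{j})$ embeds in $\pi_{n-1}$ of the fibre sphere, so
\[\ep(\pi_{n}(X))\leq se_{0}+\ep(\pi_{n}(Y)).\]
This proves the inequality for $n\geq n_{0}$, with $e=(s+t)e_{0}$. The groups $\pi_{n}(X)$ for $n<n_{0}$
are finitely generated, so a single enlargement of $e$ deals with them at all primes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
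Take $T$ and $e$ from Theorem~\ref{reduction}, and take $M$ from Theorem~\ref{torsion}.
If $\nu_{p}(M)$ is the $p$-adic valuation of $M$, then
$\ep(\pi_{n}(X))\leq e+\nu_{p}(M)\lceil\log_{2}n\rceil$, as asserted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{relative}]
Suppose that $X$ is elliptic and that $X\to X'$ is a rational equivalence of finite complexes.
Then $X'$ is elliptic too. For large $n$ the exact sequence
\[\pi_{n}(X')\longrightarrow\pi_{n}(X',X)\longrightarrow\pi_{n-1}(X)\]
consists of finite groups, so~(b) follows from Theorem~\ref{main} and~(\ref{exact}).
Clearly~(b) implies~(c).

Now suppose that $X$ is hyperbolic, and let $p$ be any prime. Take $f\colon X\to X'$ from
Proposition~\ref{divisible}. Let $n=m+1$ be one of the infinitely many dimensions with
$\pi_{n}(X)\otimes\Q\neq 0$. Let $P$ be the quotient of $\pi_{m}(\Omega X')\otimes\Zp$ by its torsion
subgroup. This is a nonzero, finitely generated, free $\Zp$-module. For $\alpha\in\pi_{m}(\Omega X)$ we have
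$h((\Omega f)_{\ast}\alpha)=p^{4m}z$ for some homology class $z$. Proposition~\ref{hurewicz} gives
\[p^{m+1}(\Omega f)_{\ast}\alpha=p^{4m}\rho(z).\]
So the image of $\pi_{m}(\Omega X)$ in $P$ lies in $p^{3m-1}P\subseteq p^{n}P$. Hence the cokernel of
$f_{\ast}\colon\pi_{n}(X)\to\pi_{n}(X')$ maps onto $\Z/p^{n}$. This cokernel is a subgroup of the finite
group $\pi_{n}(X',X)$. Therefore $\ep(\pi_{n}(X',X))\geq n$ for infinitely many $n$, and~(c) fails.
\end{proof}

It remains to show that the conclusion of Theorem~\ref{main} can fail for a hyperbolic complex.
The example uses the method of encoding an algebra in a loop space that goes back to
Anick~\cite{An} and Avramov~\cite{Av}.

\begin{proposition}
   \label{example}
   For each prime $p$ there is an $8$-dimensional finite complex $X$ such that $\pi_{2k+7}(X)$ has
   an element of order $p^{k}$ for every $k\geq 1$.
\end{proposition}

\begin{proof}
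Let $W$ be a wedge of seven copies of $S^{3}$, and let $a,b,c,a',b',c',t\in\pi_{2}(\Omega W)$ be the
adjoints of the inclusions. For a word $w=x_{1}\cdots x_{j}$ in the first six letters, write $w\cdot t$
for the Samelson product $[x_{1},[\ldots,[x_{j},t]\ldots]]$, and extend this notation linearly. Form $X$
by attaching cells to $W$ along the adjoints of
\[[x,y'],\qquad x\cdot t-x'\cdot t,\qquad(ab-p\,ba)\cdot t,\qquad ca\cdot t,\]
where $x$ and $y$ range over $\{a,b,c\}$.

By the Jacobi identity, bracketing with a primed letter commutes in $\pi_{\ast}(\Omega X)$ with
bracketing with an unprimed one. So $wx\cdot t=x'\cdot(w\cdot t)$ for every unprimed word $w$ and
$x\in\{a,b,c\}$. It follows that $w\mapsto w\cdot t$ defines an additive map
\[\phi\colon R=\Z\langle a,b,c\rangle/(ab-p\,ba,\ ca)\longrightarrow\pi_{\ast}(\Omega X).\]

We claim that $\phi$ is injective. For $w\in R$ let $\tau_{w}$ be the endomorphism $(s,n)\mapsto(nw,0)$
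of $R\oplus\Z$. Let $t$ act on $R\oplus\Z$ as $\tau_{1}$. For $x\in\{a,b,c\}$, let $x$ and $x'$ act on $R$ by
left and right multiplication by $x$ respectively, and as zero on $\Z$. Then $[x,y']=0$,
$[x,\tau_{w}]=\tau_{xw}$ and $[x',\tau_{w}]=\tau_{wx}$. So the Hurewicz images of all the attaching classes
act as zero. Sending the remaining generators of the Adams--Hilton model of $X$ to zero, we obtain an
action of $H_{\ast}(\Omega X;\Z)$ on $R\oplus\Z$ in which $h(\phi(w))$ acts as $\tau_{w}$. This proves the claim.

The words $w_{i}=cb^{i}ab^{k-i}$, for $0\leq i\leq k$, span a direct summand of $R$. Its defining relations are
$w_{0}=0$ and $w_{i}=p\,w_{i+1}$ for $i<k$. So $w_{k}$ has order $p^{k}$, and hence so does
$\phi(w_{k})\in\pi_{2k+6}(\Omega X)\cong\pi_{2k+7}(X)$.
\end{proof}

\end{document}
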